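\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\St}{\mathcal{P}}
\newcommand{\Ahat}{\widehat{\mathrm{A}}}

\begin{document}

\title{On the homotopy type of Zoll manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simply connected Riemannian manifold whose geodesics are all closed and of the same length has the cohomology ring of a compact rank one symmetric space, its model. We prove that it is homotopy equivalent to its model when the latter is the Cayley plane. When the model is $\HP^m$, we prove the same for $m\leq3$, and for every $m$ after removing a point. We also determine the volume, without assuming that the manifold is homeomorphic to its model.
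\end{abstract}

\maketitle

\section{Introduction}

A closed connected Riemannian manifold $M$ of dimension $n\geq2$ is called \textbf{Zoll} when its unit-speed geodesics are periodic with one and the same minimal period, which we normalize to be $2\pi$. The geodesics are allowed to have self-intersections. The basic simply connected examples are the compact rank one symmetric spaces
\[
S^n,\qquad \CP^m,\qquad \HP^m,\qquad \OP^2.
\]
By a theorem of Bott and Samelson \cite{Bot54,Sam63} (see \cite{FLS15} for the case of non-simple geodesics), every simply connected Zoll manifold has the integral cohomology ring of one of these spaces, which is called its \textbf{model}.

Besse asked whether a Zoll manifold with simple geodesics must be diffeomorphic to a compact rank one symmetric space \cite[Question~7.72]{Bes78}. When the model is $S^n$ or $\CP^m$, the cohomology ring determines at least the homotopy type. For the quaternionic and octonionic models it does not, and even the homotopy version of the question has remained open; see the recent discussion by Cieliebak-Oancea-Shelukhin \cite[Section~3]{COS26}. Our first result settles this version in the octonionic case.

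\begin{maintheorem}\label{t:Cayley}
Every Zoll manifold with model $\OP^2$ is homotopy equivalent to $\OP^2$.
\end{maintheorem}

It follows from the work of Eells-Kuiper \cite{EK62} that the simply connected closed smooth manifolds with the cohomology ring of $\OP^2$ fall into fifteen homotopy types. Each type contains a Riemannian manifold in which the geodesics issuing from one particular point all return to it at the same time \cite[Appendix~C]{Bes78}. This pointed condition is all that the Bott-Samelson theorem uses, so the proof of Theorem~\ref{t:Cayley} has to involve the whole geodesic flow.

Our second result concerns the quaternionic models.

\begin{maintheorem}\label{t:quaternionic}
Let $M$ be a Zoll manifold with model $\HP^m$, $m\geq2$. The complement of a point in $M$ is homotopy equivalent to $\HP^{m-1}$. If $m\leq3$, then $M$ is homotopy equivalent to $\HP^m$.
\end{maintheorem}

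For $m\geq4$ our argument does not determine the attaching map of the top cell, and this is the only part of the homotopy question that we leave open. The conclusions of both theorems were known for Blaschke manifolds, the special Zoll manifolds whose injectivity radius equals the diameter, by work of Gluck-Warner-Yang \cite{GWY83} and Sato \cite{Sat86}; a recent preprint \cite{OAI26} asserts that these are even isometric to their models up to scale. The topological results on Blaschke manifolds rest on the fibration of each unit tangent sphere over the cut locus, which a general Zoll manifold does not have.

Our proofs go through the \textbf{manifold of geodesics} $B$, the quotient of the unit tangent bundle $Y$ by the free circle action of the geodesic flow. Let $x\in H^2(B;\Z)$ be the Euler class of $Y\to B$. Weinstein \cite{Wei74} showed that
\begin{equation}\label{e:Weinstein}
\vol(M)=\tfrac12\,\big|\langle x^{n-1},[B]\rangle\big|\,\vol(S^n),
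\end{equation}
where $S^n$ is the unit sphere. Most of the paper is spent on the following statement.

\begin{maintheorem}\label{t:ring}
Let $M$ be a Zoll manifold with model $\CP^m$, $\HP^m$, or $\OP^2$, where $m\geq2$. The graded ring $H^*(B;\Z)$, together with the class $x$, is isomorphic to the one of the model. In particular, $M$ has the same volume as its model.
\end{maintheorem}

The assertion on the volume is the form for Zoll manifolds of the so-called weak Blaschke conjecture. For spheres it is due to Weinstein \cite{Wei74} and Yang \cite{Yan80}. For projective spaces, Reznikov \cite{Rez85,Rez94} obtained it when $M$ is homeomorphic to its model, by computing $H^*(B)$ through equivariant Morse theory on the free loop space; see the accounts in \cite{RT96,McK13}. We work in the same framework. The point of Theorem~\ref{t:ring} is that nothing is assumed on the topology of $M$, so that it can be used to determine that topology.

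The proof has two steps. First, the unstable discs of the prime closed geodesics sweep out a family of spheres in $M$, which are substitutes for the projective lines. They give a presentation of $H^*(B;\Z)$ (Proposition~\ref{p:presentation}) containing a single unknown integer $c$, a coefficient of the top Pontryagin class of the negative bundle. Second, we compare the prime geodesics with their double covers (Proposition~\ref{p:doubling}). Comparing a critical manifold with its iterates in equivariant cohomology is a familiar idea, see Hingston \cite{Hin84} and Radeschi-Wilking \cite{RW17}. Here it yields an arithmetic condition on $c$, which leaves only the value of the model. The homotopy type of $M$ is then recovered from the negative bundle.

\subsection{Organization of the paper}
Section~\ref{s:energy} collects what we need from the Morse theory of closed geodesics. In Section~\ref{s:spheres} we construct the family of spheres and obtain the presentation of $H^*(B;\Z)$. In Section~\ref{s:doubling} we determine $c$, and then prove Theorems~\ref{t:ring}, \ref{t:Cayley}, and~\ref{t:quaternionic}. Appendix~\ref{a:polynomials} contains a computation with polynomials used in Section~\ref{s:doubling}.

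\section{The energy functional}\label{s:energy}

From now on, $M$ is a simply connected Zoll manifold with
\[
H^*(M)=\Z[a]/(a^{m+1}),\qquad m\geq2,\qquad d:=\deg a\in\{2,4,8\},\qquad n=dm,
\]
and $m=2$ if $d=8$. Cohomology has integer coefficients unless otherwise stated. We often omit pull-back maps from the notation.

\subsection{The critical manifolds}
Let $S^1=\R/\Z$ and $\Lambda=W^{1,2}(S^1,M)$. The circle acts on $\Lambda$ by translating the parameter, and the \textbf{energy} $E(\gamma)=\int_{S^1}\|\dot\gamma\|^2\,\diff t$ is invariant. We regard $a$ as a class on $\Lambda$ via $\gamma\mapsto\gamma(0)$. For the Morse theory of $E$, we refer to \cite{Kli78,Hin84}.

The positive critical values of $E$ are $(2\pi k)^2$, $k\geq1$. The corresponding critical set $Y_k$ consists of the loops $t\mapsto\exp(2\pi ktv)$, $v\in Y$, and we identify it with $Y$. Its nullity is $2n-1=\dim Y$, so it is non-degenerate. Since $Y$ is simply connected, the negative bundles are orientable. We denote their ranks by $\ind_k$.

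\begin{lem}\label{l:index}
We have $\ind_k=k(d-1)+(k-1)(n-1)$. The group $H_{d-1}(\Lambda,E^{-1}(0))\cong\Z$ is generated by an unstable disc of a point of $Y_1$.
\end{lem}

\begin{proof}
The linearized Poincar\'e maps are the identity. The index of a closed geodesic therefore equals its index with fixed endpoints \cite[Section~1]{BTZ82}, and counting conjugate points gives $\ind_k=k\,\ind_1+(k-1)(n-1)$. In particular $\ind_k\geq\ind_1+2$ for $k\geq2$. Hence the first non-zero homology group of $(\Lambda,E^{-1}(0))$ lies in degree $\ind_1$ and is generated by an unstable disc. On the other hand, $\Lambda$ fibers over $M$ with fiber the based loop space, and $E^{-1}(0)$ is a section. So this first group is $\pi_d(M)\cong\Z$, in degree $d-1$.
\end{proof}

For $k=0,1,2$ we set
\[
\Lambda_k:=E^{-1}[0,(7k)^2].
\]
Thus $\Lambda_0\cong M$, and for $k=1,2$ the only critical set in $\Lambda_k\setminus\Lambda_{k-1}$ is $Y_k$. There are Thom isomorphisms
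\begin{equation}\label{e:Thom}
H^*_{S^1}(\Lambda_k,\Lambda_{k-1})= H^*_{S^1}(Y_k)\,U_k,\qquad
H^*(\Lambda_k,\Lambda_{k-1})= H^*(Y)\,U_k,
\end{equation}
with $\deg U_k=\ind_k$.

The circle acts freely on $Y_1$. The negative bundle of $Y_1$ is therefore the pull-back, under $\varpi:Y\to B$, of an oriented Euclidean vector bundle
\[
N\to B,\qquad \mathrm{rank}\,N=d-1.
\]
The sublevel set $\{E<4\pi^2\}$ deformation retracts equivariantly onto $\Lambda_0$. So there is an equivariant map of the disc and sphere bundles
\[
\Gamma:\big(D(\varpi^*N),S(\varpi^*N)\big)\to(\Lambda_1,\Lambda_0)
\]
which is the inclusion of $Y_1$ on the zero section and induces \eqref{e:Thom} for $k=1$.

\subsection{Gysin sequences}
Let $DM$ be the unit disc bundle of $TM$, and $U_M\in H^n(DM,Y)$ the Thom class for the orientation in which the Euler class is $(m+1)a^m$. The Gysin sequence of $\pi:Y\to M$ gives
\begin{equation}\label{e:HY}
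H^{\mathrm{even}}(Y)=\frac{\Z[a]}{((m+1)a^m,\,a^{m+1})},\qquad
H^{\mathrm{odd}}(Y)=\bigoplus_{j=0}^{m-1}\Z\,a^jy,
\end{equation}
where $y\in H^{n+d-1}(Y)$ is mapped to $a\,U_M$ by the connecting homomorphism.

The next lemma is standard; compare \cite[Section~3.1]{Son25}.

\begin{lem}\label{l:HB}
The ring $H^*(B)$ is torsion-free and concentrated in even degrees. For even $j$ there is an exact sequence
\begin{equation}\label{e:Gysin}
0\to H^{j+1}(Y)\xrightarrow{\ \varpi_*\ }H^j(B)\xrightarrow{\ x\ }H^{j+2}(B)\xrightarrow{\ \varpi^*\ }H^{j+2}(Y)\to0,
\end{equation}
and the Poincar\'e polynomial of $B$ is
\begin{equation}\label{e:Poincare}
\frac{(1-t^n)(1-t^{n+d})}{(1-t^2)(1-t^d)}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e:HY} and induction in the Gysin sequence of $\varpi$, the group $H^j(B)$ is free for even $j\leq n-2$ and zero for odd $j\leq n-1$. The same then holds for $H_j(B)$ with $j\leq n-2$. Since $B$ is simply connected of dimension $2n-2$, Poincar\'e duality gives the first assertion. The Gysin sequence now splits into the sequences \eqref{e:Gysin}, which imply \eqref{e:Poincare}.
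\end{proof}

In particular, $H^*(B)$ is generated by $x$ and by any class $\hat a\in H^d(B)$ with $\varpi^*\hat a=a$. We set
\[
z:=x^{d/2},
\]
so that $\hat a,z$ is a basis of $H^d(B)$.

\section{The family of spheres}\label{s:spheres}

\subsection{Construction}
Let $L\to B$ be the complex line bundle whose circle bundle is $Y$. Consider the bundle of $d$-spheres
\[
\rho:S:=S(N\oplus L)\to B,
\]
which contains $Y=S(L)$ and $Z:=S(N)$. The space $S$ is obtained from $D(\varpi^*N)=D(N)\times_BY$ by collapsing the circle orbits in the boundary, via $(w,v)\mapsto(w,\sqrt{1-\|w\|^2}\,v)$. Since $\Gamma$ is equivariant and sends the boundary to constant loops, the map $(w,v)\mapsto\Gamma(w,v)(0)$ descends to a map
\[
\phi:S\to M,\qquad \phi|_Y=\pi.
\]
We set $A:=\phi^*a$.

\begin{lem}
The class $A$ restricts to a generator of $H^d$ of each fiber of $\rho$.
\end{lem}

\begin{proof}
The evaluation map extends to $(\Lambda\times S^1)\cup(\Lambda_0\times D^2)$. It thus defines a homomorphism $H_{d-1}(\Lambda,\Lambda_0)\to H_d(M)$, which sends a relative cycle to the cycle swept out by its loops. This homomorphism is onto, since $H_d(M)=\pi_d(M)$. It sends the generator in Lemma~\ref{l:index} to the image under $\phi_*$ of the class of a fiber.
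\end{proof}

We orient the fibers so that $\rho_*A=1$. By the Leray-Hirsch theorem, $H^*(S)$ is a free $H^*(B)$-module with basis $1,A$. We define $\sigma,\sigma'\in H^*(B)$ by
\[
A^2=\sigma A-\sigma'.
\]
The classes $h_j:=\rho_*(A^{j+1})$ satisfy
\begin{equation}\label{e:h}
h_0=1,\qquad h_1=\sigma,\qquad h_{j+1}=\sigma h_j-\sigma'h_{j-1}.
\end{equation}
Since $a^{m+1}=0$, we have $h_j=0$ for all $j\geq m$.

Let $e_\rho$ be the Euler class of the vertical tangent bundle of $\rho$. We have $\rho_*e_\rho=2$, and $e_\rho^2=p_{d/2}(N\oplus L)$ comes from $B$. It follows that
\begin{equation}\label{e:discriminant}
e_\rho=2A-\sigma,\qquad \sigma^2-4\sigma'=x^2\,p_{d/2-1}(N).
\end{equation}
Along $Y$ the vertical tangent bundle has a nowhere vanishing section, so $\varpi^*\sigma=2a$. We can therefore choose $\hat a$ so that
\[
\sigma=2\hat a+\epsilon z,\qquad \epsilon\in\{0,1\}.
\]
For degree reasons, $x^2p_{d/2-1}(N)=c'\hat az+c''z^2$ for some integers $c',c''$. Hence
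\[
4(\sigma'-\hat a^2)=(4\epsilon-c')\hat az+(\epsilon-c'')z^2.
\]
By \eqref{e:HY} and \eqref{e:Gysin}, multiplication by $z$ is injective on $H^d(B)$, with cokernel $H^{2d}(Y)$, which is $\Z$ or $\Z/3$. Therefore
\begin{equation}\label{e:mod4}
c'\equiv0,\qquad c''\equiv\epsilon\qquad\pmod 4,
\end{equation}
and
\begin{equation}\label{e:sigma'}
\sigma'=\hat a^2+\big(\epsilon-\tfrac{c'}4\big)\hat az+\tfrac{\epsilon-c''}4z^2.
\end{equation}

\subsection{A presentation of the cohomology ring}
The last formulas and \eqref{e:h} define $\sigma$, $\sigma'$, and the $h_j$ as elements of the polynomial ring $\RR:=\Z[x,\hat a]$. Notice that $h_j\equiv(j+1)\hat a^j$ modulo $x$.

\begin{prop}\label{p:presentation}
We have $H^*(B)=\RR/(h_m,h_{m+1})$.
\end{prop}

\begin{proof}
The polynomial
\[
G:=(m+1)h_{m+1}-\big((m+1)\sigma-m\hat a\big)h_m
\]
is divisible by $x$. Let $\kappa\in H^{n+d-2}(B)$ be the class of $G/x$. Since $x\kappa=0$, we have $\kappa=\ell\,\varpi_*y$ for some integer $\ell$. We claim that $\ell=\pm1$.

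Set $\RR':=\RR[A]/(A^2-\sigma A+\sigma')$ and $A':=A-\hat a$. The kernel of the homomorphism $\RR'\to\Z[a]$ given by $x\mapsto0$, $\hat a\mapsto a$, $A\mapsto a$ is the free $\RR$-module $\mathfrak a=\RR x\oplus\RR A'$. The classes $x,A'\in H^*(S)$ vanish on $Y$, and so lift to classes $\tilde x,\tilde A'\in H^*(S,Y)$. We take for $\tilde x$ the pull-back of the Thom class of $L$ under the projection $(S,Y)\to(D(L),Y)$. The connecting homomorphism of $(S,Y)$ then satisfies
\begin{equation}\label{e:deltay}
\delta y=\pm(\varpi_*y)\,\tilde x.
\end{equation}
Let $\lambda:\mathfrak a\to H^*(S,Y)$ be the $\RR$-linear map with $\lambda(x)=\tilde x$ and $\lambda(A')=\tilde A'$. By \eqref{e:HY}, the homomorphism $H^j(S,Y)\to H^j(S)$ is injective for even $j<n+d$. Thus $\lambda(A'x)=A'\tilde x$ and $\lambda(A'A')=A'\tilde A'$, which means that $\lambda$ is $\RR'$-linear.

Since $DM$ is the mapping cylinder of $\pi=\phi|_Y$, there is a map $\hat\phi:(S,Y)\to(DM,Y)$ that is the identity on $Y$ and whose projection to $M$ is homotopic to $\phi$. The class $\hat\phi^*U_M$ has image $(m+1)A^m$ in $H^n(S)$. By injectivity in degree $n$,
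\[
\hat\phi^*U_M=\lambda\big((m+1)A^m-h_m\big).
\]
In $\RR'$ we have $A^{m+1}=h_{m+1}-(\sigma-A)h_m$, and hence
\[
A\big((m+1)A^m-h_m\big)=G+mh_mA'.
\]
Therefore
\[
\delta y=\hat\phi^*(a\,U_M)=\lambda(G+mh_mA')=\kappa\,\tilde x=\pm\ell\,\delta y,
\]
where the last equality is \eqref{e:deltay}. The class $\delta y$ has infinite order, since $H^{\mathrm{odd}}(S)=0$. This proves the claim.

By the claim, \eqref{e:HY}, and \eqref{e:Gysin}, the annihilator of $x$ in $H^*(B)$ is generated by $\kappa$. Let $f\in\RR$ be a homogeneous polynomial that vanishes in $H^*(B)$. The reductions of $h_m$ and $h_{m+1}$ modulo $x$ generate the ideal $((m+1)\hat a^m,\hat a^{m+1})$. So $f\equiv xf'$ modulo $(h_m,h_{m+1})$ for some $f'$, whose class is annihilated by $x$. Hence $f'=f''+g\,G/x$, where $g\in\RR$ and $f''$ vanishes in $H^*(B)$. Since $G\in(h_m,h_{m+1})$, induction on the degree gives $f\in(h_m,h_{m+1})$.
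\end{proof}

\subsection{Congruences}

\begin{lem}\label{l:congruences}
We have $\epsilon=1$. If $d\geq4$, then
\begin{equation}\label{e:c}
x^2\,p_{d/2-1}(N)=\sigma^2-4\sigma'=c\,\sigma z-z^2
\end{equation}
for an integer $c\equiv2\pmod4$. Moreover:
\begin{itemize}
\item[$\mathrm{(i)}$] if $d=8$, then $c$ is divisible by $3$;
\item[$\mathrm{(ii)}$] if $d=4$ and $m\geq3$, then $c$ is divisible neither by $3$ nor by $5$.
\end{itemize}
\end{lem}

\begin{proof}
Let $q$ be a prime. By Proposition~\ref{p:presentation}, the ring $\RR/(q,h_m,h_{m+1})$ is finite. So $\sigma$ and $\sigma'$ have no common zero in $\overline{\mathbb F}{}_q^{\,2}$ other than the origin. For $q=2$ this excludes $\epsilon=0$, since $\sigma$ would vanish identically. Thus $\epsilon=1$, and
\[
\sigma^2-4\sigma'=c\,\sigma z-\nu z^2,\qquad c:=c'/2,\quad \nu:=c-c''.
\]
By \eqref{e:mod4}, $c$ is even and $\nu\equiv c-1\pmod4$. If an odd prime $q$ divided $\nu$, the point $x=1$, $\hat a=-1/2$ would be a common zero. Hence $\nu=\pm1$. To obtain \eqref{e:c} and $c\equiv2\pmod 4$, it is enough to show that $\nu\equiv1\pmod3$ when $d\geq4$.

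Let $U$ be the Thom class of $N\oplus L$, with the sign for which the connecting homomorphism of $(D(N\oplus L),S)$ sends $A^{j+1}$ to $h_jU$. If $p(N\oplus L)=\prod(1+v_i^2)$, the total Steenrod power at an odd prime $q$ satisfies $\St U=\prod(1+v_i^{q-1})\,U$.

Suppose that $d=8$ and $q=3$. Then $\St^1a=\St^3a=0$ for degree reasons, and $\St^2a=-\St^1\St^1a=0$. So the first three Pontryagin classes of $N\oplus L$ vanish modulo $3$, and
\[
x^2(c\sigma-\nu z)=p_3(N)\equiv-x^6\pmod3.
\]
This gives $c\equiv0$ and $\nu\equiv1$ modulo $3$.

Suppose that $d=4$, so that $p_1(N)=c\sigma-\nu z$. Writing $\St^1a=\ell_q\,a^{(q+1)/2}$, we obtain
\[
\ell_q\,h_{(q-1)/2}\equiv z^{(q-1)/2}+(c\sigma-\nu z)^{(q-1)/2}\pmod q.
\]
For $q=3$ this says that $\nu\equiv1$ and $c\equiv\ell_3$. Now let $m\geq3$. Then $\St^1\St^1a=-a^3\neq0$ modulo $3$, so $c\not\equiv0\pmod3$. If $5$ divided $c$, we would have $\ell_5(3\sigma^2-z^2)/4\equiv2z^2\pmod5$. This is impossible, since $\sigma^2$ and $z^2$ are linearly independent modulo $5$.
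\end{proof}

Replacing $a$ by $-a$ changes the signs of $\sigma$ and $c$. When $d\geq4$, we fix the generator $a$ by requiring that $c>0$.

\section{Doubling the geodesics}\label{s:doubling}

In this section we prove the following statement, and deduce the main theorems from it.

\begin{prop}\label{p:c}
If $d=4$ then $c=2$, and if $d=8$ then $c=6$.
\end{prop}

Until the end of its proof we assume that $d\geq4$, and we take cohomology with coefficients in the ring
\[
R:=\Z[\tfrac1{30}]\ \text{ if }m=2,\qquad R:=\Q\ \text{ if }m\geq3.
\]

\subsection{Some classes annihilated by $x$}
Set $b:=\sigma/2$, and let $A_\pm=b\pm\frac12\sqrt{2cbz-z^2}$ be the formal roots of $A^2-\sigma A+\sigma'$. In $\Q[b,z]$ we define
\[
\mu_j:=\frac{h_j}{j+1}=\frac{A_+^{j+1}-A_-^{j+1}}{(j+1)(A_+-A_-)},\qquad
P_j:=\frac{A_+^j+A_-^j}2 .
\]
These polynomials are homogeneous of degree $j$ and monic in $b$, and they satisfy
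\begin{equation}\label{e:recursions}
P_{j+1}=h_{j+1}-b\,h_j=b\,P_j+\tfrac14(2cbz-z^2)\,h_{j-1}.
\end{equation}
We define rational numbers $t_i(j)$, with $t_0(j)=1$, by
\begin{equation}\label{e:t}
P_j=\sum_{i=0}^j t_i(j)\,z^i\mu_{j-i}.
\end{equation}
For $j\leq m+2$, the numbers $t_i(j)$ and the coefficients of $\mu_j$ lie in $R$, and $j+1$ is a unit of $R$. We set $r:=2^{-d/2}$ and, for $j\in\{m+1,m+2\}$, we consider the classes in $H^*(B)$ defined by the polynomials
\[
\kappa_j:=\frac{j+1}x\sum_{i=1}^jt_i(j)\,z^i\mu_{j-i},\qquad
\Psi_j:=\frac1x\sum_{i=1}^j(1-r^i)\,t_i(j)\,z^i\mu_{j-i}.
\]
As polynomials, $x\kappa_j=(j+1)P_j-h_j$. By \eqref{e:recursions}, $P_{m+1}$ lies in the ideal $(h_m,h_{m+1})$, and
\[
\kappa_{m+2}-b\,\kappa_{m+1}=\frac{m+2}4\cdot\frac{2cbz-z^2}{x}\,h_m.
\]
So in $H^*(B)$ we have
\begin{equation}\label{e:kappa}
x\,\kappa_{m+1}=0,\qquad \kappa_{m+2}=b\,\kappa_{m+1}.
\end{equation}

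\subsection{The doubling map}
Let $\iota:\Lambda\to\Lambda$ be given by $\iota(\gamma)(t)=\gamma(2t)$. It is equivariant as a map $\Lambda'\to\Lambda$, where $\Lambda'$ is the space $\Lambda$ with the circle acting at twice the speed. The natural map from the Borel construction of $\Lambda'$ to the one of $\Lambda$ has fiber $B(\Z/2)$, so it induces an isomorphism in cohomology with coefficients in $R$. Composing $\iota^*$ with the inverse of this isomorphism, we obtain an endomorphism $\Phi$ of $H^*_{S^1}(\Lambda,\Lambda_0)$, and likewise for the other invariant pairs.

We write $H^*_{S^1}(\Lambda_0)=H^*(M)[u]$, where $u\in H^2(BS^1)$ is the generator that restricts to $x$ on $Y_1$. We denote by
\[
\delta:H^*(M)[u]\to H^{*+1}_{S^1}(\Lambda,\Lambda_0),\qquad
\tr:H^*(\Lambda,\Lambda_0)\to H^{*-1}_{S^1}(\Lambda,\Lambda_0)
\]
the connecting homomorphism and the integration over the circle. The map of Borel constructions above pulls $u$ back to $2u$, and is covered by a map of circle bundles of degree $2$ on the fibers. Therefore
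\begin{equation}\label{e:Phi}
\Phi\,\delta f(a,u)=\delta f(a,u/2),\qquad \Phi\circ\tr=2\,\tr\circ\iota^*.
\end{equation}
The image of $\tr(\omega)$ in ordinary cohomology is $\Delta\omega$, where $\Delta$ is the operator of degree $-1$ induced by the circle action. The image of $\delta f$ in ordinary cohomology is zero, since $\Lambda_0$ is a retract of $\Lambda$.

\begin{lem}\label{l:omega}
Every class in $H^{n+2d-2}(\Lambda_1,\Lambda_0)$ is the restriction of a class $\omega\in H^{n+2d-2}(\Lambda,\Lambda_0)$. In rational cohomology, any such $\omega$ satisfies
\[
\iota^*\omega=2\omega,\qquad \iota^*(a\omega)=2a\omega,\qquad (m+2)\,\Delta(a\omega)=(m+3)\,a\,\Delta\omega.
\]
\end{lem}

\begin{proof}
We have $\ind_2=n+2d-3$, $H^2(Y)=0$, and $\ind_k>n+2d-1$ for $k\geq3$. So $H^{n+2d-1}(\Lambda,\Lambda_1)=0$, which gives the first assertion.

The relative cohomology injects into $H^*(\Lambda;\Q)$, where we verify the identities. The minimal model of $M$ has generators $a,w$ with $\diff w=a^{m+1}$. The one of $\Lambda$ has two more generators $\bar a,\bar w$, of degrees $d-1$ and $n+d-2$, with $\diff\bar a=0$ and $\diff\bar w=-(m+1)a^m\bar a$ \cite{VS76}. The operator $\Delta$ is induced by the derivation $a\mapsto\bar a$, $w\mapsto\bar w$ that kills $\bar a$ and $\bar w$ \cite{VB85}. The map $\iota$ fixes $a$ and $w$, and multiplies $\bar a$ and $\bar w$ by $2$ \cite{BFG91}.

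In degree $n+2d-2$, the cocycles are the multiples of $\omega_0=a\bar w-(m+1)\bar aw$. The lemma follows from $\iota^*\omega_0=2\omega_0$, $\Delta\omega_0=(m+2)\bar a\bar w$, and $\Delta(a\omega_0)=(m+3)a\bar a\bar w$.
\end{proof}

\begin{prop}\label{p:doubling}
There exist $e\in H^{n+d-2}(B;R)$ and $\beta,\gamma\in R$ such that
\[
\Psi_{m+1}=\beta\,e,\qquad \Psi_{m+2}=(\beta b+\gamma z)\,e.
\]
\end{prop}

\begin{proof}
On the boundary of the disc bundle, $\Gamma$ descends to $\phi|_Z:Z\to M$. The submanifold $Z\subset S$ is the transverse zero set of a section of $\rho^*L$. So the integral of $A^{l+1}$ over the fibers of $Z\to B$ is $\rho_*(xA^{l+1})=x\,h_l$. For a suitable sign of $U_1$, this means that
\begin{equation}\label{e:Gammadelta}
\Gamma^*\delta(u^ia^{l+1})=x^{i+1}h_l\,U_1.
\end{equation}
For $j\in\{m+1,m+2\}$ we set
\[
f_j:=(j+1)\sum_{i=1}^j\frac{t_i(j)}{j-i+1}\,u^{di/2-2}\,a^{j-i+1}\in H^*(M)[u].
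\]
By \eqref{e:Gammadelta} and \eqref{e:Phi},
\begin{equation}\label{e:first}
\Gamma^*\delta f_j=\kappa_j\,U_1,\qquad
\Gamma^*\Phi\,\delta f_j=4\big(\kappa_j-(j+1)\Psi_j\big)U_1.
\end{equation}

We now extend $\kappa_jU_1$ to $\Lambda$ in a second way. By \eqref{e:kappa} and \eqref{e:Gysin}, $\kappa_{m+1}$ lies in the image of $\varpi_*$. Lemma~\ref{l:omega} thus provides $\omega\in H^{n+2d-2}(\Lambda,\Lambda_0)$ with $\Gamma^*\tr(\omega)=\kappa_{m+1}U_1$. Set $\omega_{m+1}:=\omega$ and $\omega_{m+2}:=a\omega$. We have
\begin{equation}\label{e:second}
\Gamma^*\tr(\omega_j)=\kappa_j\,U_1,\qquad \Gamma^*\Phi\,\tr(\omega_j)=4\kappa_j\,U_1.
\end{equation}
The first identity follows from $\varpi^*b=a$, the projection formula, and \eqref{e:kappa}. The second one holds rationally by \eqref{e:Phi} and Lemma~\ref{l:omega}, and hence over $R$, since $H^*(B)$ is torsion-free.

By \eqref{e:first} and \eqref{e:second}, the classes
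\[
W_j:=\frac{\delta f_j-\tr(\omega_j)}{j+1}\in H^*_{S^1}(\Lambda,\Lambda_0)
\]
satisfy
\[
\Gamma^*W_j=0,\qquad \Gamma^*\Phi W_j=-4\Psi_j\,U_1.
\]
The restriction of $W_j$ to $(\Lambda_2,\Lambda_0)$ therefore comes from a class $\beta_jU_2\in H^*_{S^1}(\Lambda_2,\Lambda_1)$. Here we identify $H^*_{S^1}(Y_2)$ with $H^*_{S^1}(Y_1)=H^*(B)$ by means of $\Phi$. Since $\deg W_{m+1}=\ind_2$, we can write
\[
\beta_{m+1}=\beta,\qquad \beta_{m+2}=\beta'b+\gamma z,\qquad \beta,\beta',\gamma\in R.
\]

The map $\iota$ multiplies $E$ by $4$. It sends $(\Lambda_1,\Lambda_0)$ to $(\Lambda_2,\Lambda_1)$, and a small tubular neighborhood of $Y_1$ into one of $Y_2$. So
\[
\Phi:H^*_{S^1}(\Lambda_2,\Lambda_1)\to H^*_{S^1}(\Lambda_1,\Lambda_0)
\]
is $H^*(B)$-linear for the module structures in \eqref{e:Thom}. If we define $e$ by $\Phi U_2=-4e\,U_1$, we obtain $\Psi_j=\beta_j\,e$.

It remains to show that $\beta'=\beta$. In ordinary rational cohomology, $W_j$ becomes $-\Delta\omega_j/(j+1)$, and so $W_{m+2}=a\,W_{m+1}$ there by Lemma~\ref{l:omega}. Hence $(\beta'-\beta)\,a\,U_2$ lies in the kernel of
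\[
H^{n+3d-3}(\Lambda_2,\Lambda_1;\Q)\to H^{n+3d-3}(\Lambda_2,\Lambda_0;\Q).
\]
This kernel is a quotient of $H^{n+3d-4}(\Lambda_1,\Lambda_0;\Q)\cong H^{n+2d-3}(Y;\Q)$, which vanishes by \eqref{e:HY}, since $d$ does not divide $2d-2$.
\end{proof}

\subsection{The value of $c$}

\begin{proof}[Proof of Proposition~\ref{p:c} for $m=2$]
Set $I:=c^2+3$. The relations $h_2=h_3=0$ give
\begin{equation}\label{e:plane}
3\sigma^2+c\,\sigma z-z^2=0,\qquad \sigma^3=0,\qquad \sigma z^2=c\,\sigma^2z,\qquad z^3=I\,\sigma^2z.
\end{equation}
So the top cohomology group of $B$ is freely generated over $R$ by $x^{d/2-1}\sigma^2z$. Since $r^2-r^3$ is a unit of $R$, it is also generated by
\[
v:=(r^2-r^3)\,x^{d/2-1}\sigma^2z.
\]
Expanding $P_3$ and $P_4$, we find
\[
t_2(3)=-\frac I6,\quad t_3(3)=\frac c{12},\quad t_3(4)=\frac{c(2c^2+7)}{15},\quad t_4(4)=-\frac{2c^2+1}{30}.
\]
In $H^*(B)$ we have $\mu_0=1$, $\mu_1=b$, and $\mu_l=0$ for $l\geq2$. Set $Q:=1+r^{-1}+r^{-2}$, so that $1-r^3=(r^2-r^3)Q$. Using \eqref{e:plane} and $c^2(2c^2+7)=(2c^2+1)I-3$, we obtain
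\[
z\Psi_3=\frac{cI}{12}\,v,\qquad
b\Psi_3=\frac{I-3Q}{24}\,v,\qquad
\Psi_4=-\frac{r(2c^2+1)I+3Q}{30}\,v.
\]
With the notation of Proposition~\ref{p:doubling}, write $be=e_1v$ and $ze=e_2v$, where $e_1,e_2\in R$. Modulo $IR$, the last three identities become
\[
\beta e_2\equiv0,\qquad \beta e_1\equiv-\frac Q8,\qquad \gamma e_2\equiv\frac Q{40}.
\]
Since $(\beta e_1)(\gamma e_2)=(\beta e_2)(\gamma e_1)$, we conclude that $I$ divides $Q^2$ in $\Z[\frac1{30}]$.

As $c\equiv2\pmod4$, we have $I\equiv7\pmod{32}$. Moreover, a number of the form $c^2+3$ is divisible neither by $5$ nor by $9$.

If $d=4$, then $Q=21$ and $I$ divides $3\cdot7^2$. The only such divisor congruent to $7$ modulo $32$ is $7$, and so $c=2$.

If $d=8$, then $Q=273$ and $I$ divides $3\cdot7^2\cdot13^2$. By Lemma~\ref{l:congruences}(i), $I$ is a multiple of $3$, and hence it is one of
\[
3,\ 21,\ 39,\ 147,\ 273,\ 507,\ 1911,\ 3549,\ 24843.
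\]
Only $39$ is congruent to $7$ modulo $32$, and so $c=6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:c} for $m\geq3$]
Here $d=4$, $z=x^2$, and $r=1/4$. By Lemma~\ref{l:congruences}, it is enough to show that no prime $q\geq7$ divides $c$. Assume that one does. We shall use the polynomials $\tau_i$ of Lemma~\ref{l:tau}, and we set $j:=m+1\geq4$.

Let $\mathcal M$ be the quotient of $\Q[x,b]$ by the $\Q[x]$-submodule spanned by the $\mu_l$ with $l\geq m$. It is a free $\Q[x]$-module with basis $\mu_0,\ldots,\mu_{m-1}$, and it surjects onto $H^*(B)$. In each of the degrees $n+2$ and $n+6$ it has dimension $m$, while by \eqref{e:Poincare} the dimension of $H^*(B)$ in these degrees is $m$ and $m-1$ respectively. Since $t_2(j)\neq0$ by Lemma~\ref{l:tau}, we draw two conclusions. First, $\Psi_j\neq0$ in $H^*(B)$, and thus $\beta\neq0$ in Proposition~\ref{p:doubling}. Second, the kernel of $\mathcal M\to H^*(B)$ in degree $n+6$ is spanned by $xP_j$.

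Let $\Psi_j'$ be the polynomial $\Psi_j$ without its summand $i=1$, which vanishes in $H^*(B)$. By Proposition~\ref{p:doubling}, there are $\gamma_1,\gamma_2\in\Q$ such that
\begin{equation}\label{e:inM}
\Psi_{j+1}-b\,\Psi_j'=\gamma_1\,z\Psi_j'+\gamma_2\,xP_j\qquad\text{in }\mathcal M.
\end{equation}
By \eqref{e:recursions} and \eqref{e:t},
\[
b\,\mu_l=\mu_{l+1}-\frac1{l+1}\sum_{k=1}^{l+1}t_k(l+1)\,z^k\mu_{l+1-k}.
\]
For $i=3,4,5$ we have $0\leq j+1-i\leq m-1$. We compare the coefficients of $z^i\mu_{j+1-i}/x$ in \eqref{e:inM}, and divide by $j(j-1)\cdots(j-i+2)\neq0$. The result is
\begin{equation}\label{e:three}
\xi_i=\big(\gamma_1(1-r^{i-1})+\gamma_2\big)\,\tau_{i-1}(j),\qquad i=3,4,5,
\end{equation}
where
\begin{align*}
\xi_i:={}&(1-r^i)\big((j+1)\,\tau_i(j+1)-(j-i+1)\,\tau_i(j)\big)\\
&+\sum_{k=2}^{i-1}(1-r^k)\,\tau_k(j)\,\tau_{i-k}(j-k+1).
\end{align*}

By Lemma~\ref{l:tau}, the $\xi_i$ lie in the localization $\Z_{(q)}$, and $\tau_2(j)$, $\tau_4(j)$ are units of this ring. So is $r^2-r^4=15/256$. The cases $i=3$ and $i=5$ of \eqref{e:three} therefore show that $\gamma_1,\gamma_2\in\Z_{(q)}$. Since $\tau_3(j)\equiv0$, the case $i=4$ gives $\xi_4\equiv0\pmod q$. However, Lemma~\ref{l:tau} also gives
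\[
\xi_4\equiv-\frac{4(1-r^4)}{720}+\frac{1-r^2}{144}=\frac1{1024}\pmod q,
\]
a contradiction.
\end{proof}

\subsection{Proof of the main theorems}
We return to integer coefficients.

\begin{proof}[Proof of Theorem~\ref{t:ring}]
By \eqref{e:discriminant}, \eqref{e:sigma'}, Lemma~\ref{l:congruences}, and Proposition~\ref{p:c}, we have $\sigma=2\hat a+z$ and
\[
\sigma'=
\begin{cases}
\hat a^2+\hat az & \text{if }d=2,\\
\hat a^2 & \text{if }d=4,\\
\hat a^2-2\hat az-z^2 & \text{if }d=8.
\end{cases}
\]
The presentation in Proposition~\ref{p:presentation} thus depends only on $d$ and $m$. It applies to the model as well, which is itself a Zoll manifold. The assertion on the volume follows from \eqref{e:Weinstein}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Cayley}]
We have $M\simeq S^8\cup_fe^{16}$, with the cells oriented by $a$ and $a^2$, so that $f$ has Hopf invariant $1$. The kernel of the suspension $\pi_{15}(S^8)\to\pi_7^s\cong\Z/240$ is generated by the Whitehead square, which has Hopf invariant $\pm2$. So $f$ is determined by its stable class.

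The $5$-primary part of this class is detected by $\St^1$ \cite{Tod62}. The complex $e$-invariant is an isomorphism $\pi_7^s\to\frac1{240}\Z/\Z$ \cite{Ada66}. Concretely, there is $\xi\in\widetilde K(M)$ with
\[
\ch\,\xi=a+\tfrac t{240}\,a^2,\qquad t\in\Z,
\]
and $t$ modulo $48$ determines the $2$-primary and $3$-primary parts of the stable class. We shall prove that
\begin{equation}\label{e:goal}
\St^1a\equiv2a^2\pmod5,\qquad t\equiv-1\pmod{48}.
\end{equation}
Since this applies to $\OP^2$ too, the theorem will follow.

We shall use the Becker-Gottlieb transfer of $\rho$ \cite{BG75}. In cohomology it is given by $T(\cdot)=\rho_*(e_\rho\,\cdot\,)$. Being induced by a stable map, it commutes with Steenrod operations and sends $\ch\,K(S)$ into $\ch\,K(B)$. By \eqref{e:discriminant},
\[
T(A)=\sigma,\qquad T(A^2)=2h_2-\sigma^2=-\sigma^2.
\]

\emph{The prime $5$.} If $\St^1a=\ell a^2$, then $\St^1\sigma=-\ell\sigma^2$. Moreover $\St^1z=4z^2$. We apply $\St^1$ to the first relation in \eqref{e:plane}, with $c=6$, and obtain
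\[
0=-6\ell\,\sigma^2z+24\,\sigma z^2-8z^3=-(6\ell+168)\,\sigma^2z.
\]
The class $\sigma^2z$ spans $H^{24}(B;\mathbb F_5)\neq0$, and so $\ell\equiv2\pmod5$.

\emph{The residue of $t$ modulo $24$.} By \eqref{e:c} we can write
\[
p_1(N)=n_1x^2,\qquad p_2(N)=n_2\,\sigma+n_3\,z,\qquad p_3(N)=x^2(6\sigma-z),
\]
with $n_1\in\Z$ and $n_2,n_3\in\Q$. Since $H^3(B)=0$, the bundle $N\oplus L$ has a spin$^c$ structure, with first Chern class $kx$ for some $k\in\Z$. By the differentiable Riemann-Roch theorem \cite{AH59} applied to $\rho$ and $\phi^*\xi$,
\[
\Theta:=\exp(kx/2)\,\Ahat(N\oplus L)\,\big(1+\tfrac t{240}\sigma\big)\in\ch\,K(B).
\]
We work modulo classes of degree larger than $12$. Every rational class is then uniquely of the form $g_0(x)+g_1(x)\sigma$ with $g_1\in\Q[x]/(x^3)$, and we call $g_1$ its $\sigma$-coefficient. The expansion
\[
\log\Ahat=-\frac{p_1}{24}+\frac{p_1^2-2p_2}{2880}-\frac{p_1^3-3p_1p_2+3p_3}{181440}+\ldots
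\]
gives $\Theta=g(x)\big(1+(u_0+u_2x^2)\sigma\big)$, where
\[
g(x)\equiv \exp(kx/2)\Big(1-\frac{n_1+1}{24}x^2\Big)\bmod x^3,\qquad
u_0=\frac{6t-n_2}{1440},\qquad u_2=\frac{n_1n_2-6}{60480}.
\]

Set $\eta:=\exp(x)-1$ and $\mathcal O:=\Z[\eta]/(\eta^3)\subset\Q[x]/(x^3)$, and notice that $\eta^2=x^2$ in $\mathcal O$. By Lemma~\ref{l:HB}, the Atiyah-Hirzebruch spectral sequence of $B$ collapses. So, in our range of degrees, $\ch\,K(B)$ has a basis
\[
1,\ \eta,\ \ldots,\ \eta^6,\ \zeta,\ \eta\zeta,\ \eta^2\zeta,
\]
where $\zeta$ has leading term $\hat a=(\sigma-z)/2$. Looking at $\Theta$ in degrees at most $4$, we see that $g$ reduces to a unit of $\mathcal O$. It follows first that $k$ is even, and then that
\[
n_1\equiv-1\pmod{24}.
\]
Let $g_\zeta$ be the $\sigma$-coefficient of $\zeta$, so that $g_\zeta(0)=1/2$. The $\sigma$-coefficient of every element of $\ch\,K(B)$ lies in $g_\zeta\mathcal O$. One such element is $T(\ch\,\phi^*\xi)$, which equals $\sigma$ in our range of degrees. Hence $1/g_\zeta=2+k_1\eta+k_2\eta^2$ for some integers $k_1,k_2$. Another one is $\Theta$, and so
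\[
(u_0+u_2\eta^2)(2+k_1\eta+k_2\eta^2)\in\mathcal O.
\]
This implies that $2u_0$ and $4u_2$ are integers, that is,
\[
n_2\in6t+720\,\Z,\qquad n_1n_2\in6+15120\,\Z.
\]
In particular $n_2$ is a multiple of $6$, and thus $n_1n_2\equiv-n_2\pmod{144}$. Since $144$ divides both $720$ and $15120$, we obtain $-6t\equiv6\pmod{144}$. Hence $t\equiv-1\pmod{24}$.

\emph{The residue of $t$ modulo $16$.} The manifold $M$ is spin, and $p_1(M)=p_3(M)=0$. Write $p_2(M)=6s\,a$ with $s\in\Q$. The number $\langle\Ahat(M)\,\ch\,\xi,[M]\rangle=(t-s)/240$ is an integer, so $s$ is an integer congruent to $t$ modulo $240$. The signature theorem reads $381p_4-19p_2^2=14175\,a^2$, and therefore
\[
\langle\Ahat(M),[M]\rangle=\frac{\langle208p_2^2-192p_4,[M]\rangle}{464486400}=\frac{s^2-1}{2^9\cdot127}.
\]
This is an integer too, as in \cite{EK62}, and so $t\equiv s\equiv\pm1\pmod{16}$. Together with $t\equiv-1\pmod{24}$, this completes the proof of \eqref{e:goal}.
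\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quaternionic}]
Since $c=2$, we have $p_1(N)=2\sigma-z=x^2+4\hat a$. In particular $w_2(N)^2\neq0$, so $w_2(N)$ is the reduction of $x$. Hence there is a Hermitian bundle $V\to B$ of rank $2$ with
\[
\mathfrak{su}(V)\cong N,\qquad \det V\cong L,\qquad c_1(V)=x,\qquad c_2(V)=-\hat a.
\]
By Proposition~\ref{p:presentation}, its classifying map $B\to BU(2)$ is surjective in cohomology, with kernel $(h_m,h_{m+1})$. Here $\sigma=c_1^2-2c_2$ and $\sigma'=c_2^2$. Both spaces are simply connected. By the relative Hurewicz theorem, the homotopy fiber $F$ of this map is $(4m-2)$-connected, $\pi_{4m-1}(F)\cong\Z$, and the primary obstruction to a section is $\pm h_m$.

Let $\hat S$ be the Borel construction of the $U(2)$-space $S^4=S(\mathfrak{su}(2)\oplus\det)$. The bundle $S\to B$ is the pull-back of $\hat S\to BU(2)$, so the map $S\to\hat S$ has homotopy fiber $F$ as well. Let
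\[
\theta\in\pi_{4m-1}(M)
\]
be the image of a generator of $\pi_{4m-1}(F)$ under $F\to S\xrightarrow{\phi}M$. Let $X$ be either $\HP^m$ or $\CP^{2m}$, and write $X=X'\cup_\chi e^{4m}$, where $X'$ is a hyperplane. Any map $X\to\hat S$ lifts to $S$ over $X'$. Composing the lift with $\phi$, we obtain a map $g:X'\to M$ such that
\[
g_*[\chi]=\pm\langle h_m,[X]\rangle\,\theta.
\]
By \eqref{e:discriminant}, the class $2g^*a$ is the pull-back of $e_\rho+c_1^2-2c_2$, which is defined on $\hat S$. We apply this construction to the two singular orbits in $S^4$.

The orbit $S(\det)$ has stabilizer $SU(2)$, and gives a map $\HP^m\to BSU(2)\to\hat S$. On $BSU(2)$ we have $e_\rho=c_1=0$ and $h_m=(m+1)(-c_2)^m$. We obtain a map
\[
g_1:\HP^{m-1}\to M,\qquad g_1^*a\text{ a generator},\qquad (g_1)_*[\chi]=\pm(m+1)\,\theta.
\]
After a homotopy, $g_1$ misses a point. It induces an isomorphism onto the homology of the complement of that point, which is simply connected. This proves the first assertion. Moreover, if $(m+1)\theta=0$, then $g_1$ extends to a map $\HP^m\to M$ that is an isomorphism of cohomology rings, and thus a homotopy equivalence.

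The orbit $S(\mathfrak{su}(2))$ has as stabilizer the diagonal torus $T^2$. If $v_1,v_2\in H^2(BT^2)$ are the Chern roots, suitably ordered, then
\[
e_\rho=v_1^2-v_2^2,\qquad c_1^2-2c_2=v_1^2+v_2^2,\qquad h_m=\sum_{i=0}^mv_1^{2i}v_2^{2m-2i}.
\]
We map $\CP^{2m}$ to $BT^2$ so that $v_1$ pulls back to zero and $v_2$ to a generator. We obtain a map
\[
g_0:\CP^{2m-1}\to M,\qquad g_0^*a=0,\qquad (g_0)_*[\chi]=\pm\theta.
\]

By means of $g_1$, we write $M\simeq\HP^{m-1}\cup_fe^{4m}$. We have $\pi_{4m-1}(\HP^{m-1})\cong\Z\oplus\pi_{4m-2}(S^3)$, where the first summand is generated by the Hopf map. Since $a^m$ generates $H^{4m}(M)$, we can orient the top cell so that $f$ differs from the Hopf map by a torsion element. Hence
\[
\pi_i(M)\cong\pi_{i-1}(S^3),\qquad i\leq4m-1.
\]
For the homotopy groups of spheres used below, see \cite{Tod62}.

Let $m=3$. Then $\theta\in\pi_{10}(S^3)\cong\Z/15$, and so we may localize $M$ away from $2$. The groups $\pi_6(M)$ and $\pi_8(M)$, both of order $2$, then vanish. As $\pi_2(M)=0$ and $g_0^*a=0$, the map $g_0$ is null-homotopic on $\CP^4$, and factors through $\CP^5/\CP^4=S^{10}$. Since $\pi_{11}(S^{10})\cong\Z/2$, we conclude that $\theta=0$ and $M\simeq\HP^3$.

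Let $m=2$. In the same way, and without localizing, $g_0$ factors through $\CP^3/\CP^2=S^6$, and so $2\theta=0$. If $\nu_4\in\pi_7(S^4)$ is the Hopf map, it follows that $2(f-\nu_4)=0$. The torsion of $\pi_7(S^4)$ injects into $\pi_3^s\cong\Z/24$, which is generated by $\nu_4$. So either $f=\nu_4$, or $f$ is stably $13\nu_4$. Write $p_1(M)=2s\,a$ with $s\in\Z$. The stable class of $f$ is $\pm s\,\nu_4$ \cite{EK62}, and by the signature theorem the $\Ahat$-genus of the spin manifold $M$ is $(s^2-1)/224$. Hence $s\equiv\pm1\pmod8$, which excludes the second case. Therefore $M\simeq\HP^2$.
\end{proof}

\appendix

\section{The coefficients $t_i(j)$}\label{a:polynomials}

In this appendix, $c$ is a non-zero even integer, and the numbers $t_i(j)$ are defined by \eqref{e:t}, with $t_i(j)=0$ for $i>j$. The proof of the following lemma is a variant of the Euler-Maclaurin formula.

\begin{lem}\label{l:tau}
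For each $i\geq1$ there is a polynomial $\tau_i$ with rational coefficients such that
\[
t_i(j)=j(j-1)\cdots(j-i+1)\,\tau_i(j),\qquad\forall j\geq0.
\]
If $q\geq7$ is a prime dividing $c$, then $\tau_1,\ldots,\tau_5$ take values in $\Z_{(q)}$ on the integers, and
\[
\tau_1\equiv\tau_3\equiv0,\qquad \tau_2\equiv-\frac1{12},\qquad \tau_4\equiv-\frac1{720}\pmod q.
\]
\end{lem}

\begin{proof}
By homogeneity we may set $z=1$. Let $c_0:=c^2/4-1$ and
\[
X=X(s):=\frac c2\,s^2-\frac{c_0}{2c}.
\]
If $b=X(s)+c/8$, then $2cb-1=c^2s^2$, and therefore $A_\pm=X(s\pm\frac12)$. The quantity $\mu_l$ is the mean value of $X^l$ on the interval $[A_-,A_+]$, which has length $cs$. So \eqref{e:t} says that the polynomial $g(X):=\sum_it_i(j)X^{j-i}$ satisfies
\[
\int_{s-1/2}^{s+1/2}s'\,g(X(s'))\,\diff s'=\frac s2\Big(X(s+\tfrac12)^j+X(s-\tfrac12)^j\Big).
\]
In terms of the operator $D=\diff/\diff s$ on polynomials in $s$, this reads
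\[
\frac{\sinh(D/2)}{D/2}(sg)=s\cosh(D/2)X^j=\cosh(D/2)(sX^j)-\tfrac12\sinh(D/2)X^j.
\]
Hence
\[
sg=\tfrac D2\coth\big(\tfrac D2\big)(sX^j)-\tfrac14DX^j.
\]
With $\partial=\diff/\diff X$, we have $D=cs\,\partial$ on polynomials in $X$, and
\[
s^{-1}D^2s=\mathcal L:=c\,(2X\partial^2+3\partial)+c_0\,\partial^2.
\]
We conclude that
\[
\sum_it_i(j)X^{j-i}=\Big(1-\frac c4\,\partial+\sum_{k\geq1}\frac{B_{2k}}{(2k)!}\,\mathcal L^k\Big)X^j,
\]
where the $B_{2k}$ are the Bernoulli numbers.

Now $\mathcal LX^l=c(2l+1)\,\partial X^l+c_0\,\partial^2X^l$. Therefore the term $\mathcal L^k$ contributes to $t_i(j)$ only if $i/2\leq k\leq i$, and its contribution is $j(j-1)\cdots(j-i+1)$ times
\[
\frac{B_{2k}}{(2k)!}\,c^{2k-i}\,c_0^{\,i-k}\,w_{i,k}(j),
\]
where $w_{i,k}$ is a polynomial with integer coefficients and $w_{2k,k}=1$. This proves the existence of the $\tau_i$.

For $k=1,\ldots,5$, the numbers $B_{2k}/(2k)!$ are
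\[
\frac1{12},\qquad -\frac1{720},\qquad \frac1{30240},\qquad -\frac1{1209600},\qquad \frac1{47900160}.
\]
The first two are units of $\Z_{(q)}$, and the others have $q$-adic valuation at least $-1$. If $k\geq3$, the exponent $2k-i$ of $c$ is at least $1$ for $i=5$, and at least $2$ for $i\leq4$. So all contributions to $\tau_1,\ldots,\tau_5$ lie in $\Z_{(q)}$. For $i\leq4$, the only ones that survive modulo $q$ are $c_0/12$ in $\tau_2$ and $-c_0^2/720$ in $\tau_4$. Since $c_0\equiv-1\pmod q$, the lemma follows.
\end{proof}

\end{document}
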